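\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\piet}{\pi_1^{\textnormal{\'et}}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
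\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Birational invariance of the fundamental group]{Birational invariance of the \'etale fundamental group for strongly $F$-regular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every proper birational morphism from a normal variety onto a strongly $F$-regular variety induces an isomorphism of \'etale fundamental groups, and has simply connected fibres. There is no restriction on the dimension or on the characteristic, and resolution of singularities is not assumed. This is the counterpart in characteristic $p$ of a theorem of Koll\'ar and Takayama on complex klt varieties.
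\end{abstract}

\maketitle

\section{Introduction}

In \cite{Kol93}, Koll\'ar showed that resolving the singularities of a complex variety does not change its fundamental group when these are quotient singularities or three-dimensional log terminal singularities. Takayama \cite{Tak03} extended this to all klt singularities, and Hacon--McKernan \cite{HM07} proved that the fibres of such a resolution are also rationally chain connected. These arguments depend on Hironaka's theorem and on Kodaira-type vanishing.

In characteristic $p>0$ the natural analogues of klt singularities are the strongly $F$-regular ones. Their local fundamental groups are finite \cite{CST18}. This implies that the fibres of a modification have finite fundamental group, but not that this group is trivial. For klt threefolds with $p>5$, resolutions and local fundamental groups have been studied through the minimal model program \cite{GNT19,XZh19,CS20}. In arbitrary dimension, globally $F$-regular varieties were recently shown to be rationally chain connected \cite{JLR26}. That property does not force simple connectedness in characteristic $p$, as Shioda's unirational Godeaux surfaces show. Resolution of singularities has been announced when $p$ is large compared with the dimension \cite{PS26}, but it is not available in general. In this paper we prove the analogue of the Koll\'ar--Takayama theorem for all strongly $F$-regular varieties.

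\begin{mainthm}[Theorem \ref{thm.main}, Corollaries \ref{cor.fibres} and \ref{cor.birational}]
Let $X$ be a strongly $F$-regular variety over an algebraically closed field of characteristic $p>0$, and let $f\colon Y\to X$ be a proper birational morphism from a normal variety. Then
\[ f_*\colon \piet(Y)\longrightarrow\piet(X) \]
is an isomorphism, and the fibre of $f$ over every closed point is simply connected.

In particular, birational proper strongly $F$-regular varieties have isomorphic \'etale fundamental groups.
\end{mainthm}

We stress that $X$ need not be $\mathbb Q$-Gorenstein and is not assumed to have a resolution. As a consequence we obtain a fixed point theorem for automorphisms, see Corollary \ref{cor.fixed}.

The proof attaches a single valuation $v$ to each closed point of $X$. It minimizes the log discrepancy minus a small multiple of an average order of vanishing. Minimality is used three times. It shows that $v$ is an Abhyankar valuation. It shows that the graded ring of $v$ behaves like a klt cone, from which we deduce that the projective models of the residue field of $v$ are simply connected. Finally, it shows that $v$ cannot split in a local cover. The substitute for vanishing theorems is the determinant of the Frobenius pushforward, which turns a bound on log discrepancies into a multilinear inequality.

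Several ideas are adapted from earlier work. Minimizing valuations, their construction by generic limits, and geodesics between them come from the theory of normalized volumes in characteristic zero \cite{Li18,JM12,Blu18,Xu20,XZ21}. Our log discrepancy is a form of those in \cite{Tem16,Can20}. The passage from filtrations to valuations follows the proof that the Berkovich spectrum is nonempty \cite{Ber90}. Iterated quotients by foliations are used as in \cite{She10}, the algebraicity argument is modelled on \cite{Bos01,BM16}, and Frobenius instability is controlled as in \cite{Lan04}. The final degeneration of curves is in the spirit of \cite{GHS03}.

\section{Notation and conventions}

\begin{convention}
The ground field $k$ is algebraically closed of characteristic $p>0$. Until Theorem \ref{thm.main} it is also uncountable. Varieties are integral and separated. Valuations are real-valued and trivial on $k$.
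\end{convention}

\begin{notation}
Let $R$ be a $k$-domain whose fraction field $K$ is finitely generated of transcendence degree $n\ge1$.
\begin{enumerate}
\item A \emph{filtration} is a function $w\colon R\to[0,\infty]$ with $w(0)=\infty$, $w(k^\times)=0$, $w(f+g)\ge\min(w(f),w(g))$ and $w(fg)\ge w(f)+w(g)$. Then $\bar w(f)=\lim w(f^N)/N$ is a filtration with $\bar w\ge w$. We call $w$ \emph{radical} if $w=\bar w$, and \emph{finite} if $\bar w(f)<\infty$ for all $f\neq0$.
\item A \emph{$p$-basis} is a tuple $x=(x_1,\dots,x_n)$ in $K$ with $dx:=dx_1\wedge\dots\wedge dx_n\ne0$. For a power $q$ of $p$, the monomials $x^\beta$ with $0\le\beta_i<q$ are then a basis of $K$ over $K^q$.
\item A basis $(e_j)$ is \emph{$\eps$-orthogonal} for a valuation $u$ if always $u(\sum c_je_j)\le\min u(c_je_j)+\eps$. It is \emph{orthogonal} if this holds with $\eps=0$.
\item A valuation of $K$ is \emph{Abhyankar} if its rational rank and the transcendence degree of its residue field add up to $n$. Its value group and residue field are then finitely generated.
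\end{enumerate}
\end{notation}

\section{Frobenius determinants and valuations}

Fix an integer $r\ge1$ prime to $p$ and a nonzero $\eta\in(\Omega^n_{K/k})^{\otimes r}$. For $t\in K^n$ put $[t]=(dt)^r/\eta\in K$. Write $m=m_q=q^n(q-1)/2$. Choose a power $q_0>1$ of $p$ such that $r$ divides both $q_0-1$ and $m_0=m_{q_0}$. From now on $q$ denotes a power of $q_0$.

For a $p$-basis $x$ and a tuple $g\in K^{q^n}$, let $\det_x(g)\in K^q$ be the determinant of $g$ in the basis $(x^\beta)$.

\begin{lemma}\label{lem.det}
For every $t\in K^n$ we have $\det_x\big((t^\beta)_\beta\big)=\det(\partial t/\partial x)^m$.
\end{lemma}

\begin{proof}
Compute in $K\otimes_{K^q}K=K[\xi_1,\dots,\xi_n]/(\xi_i^q)$, where $\xi_i=1\otimes x_i-x_i\otimes1$. Up to unitriangular changes of basis, we need the determinant of the substitution $\xi_i\mapsto1\otimes t_i-t_i\otimes1$. On the $\xi$-adic associated graded this is the linear substitution $\partial t/\partial x$. The determinant of a linear substitution is a multiplicative polynomial function of its matrix, of degree $\sum|\beta|=nm$. So it is $\det^m$.
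\end{proof}

It follows that
\[ \langle g\rangle_q={\det}_x(g)\,[x]^{m/r} \]
does not depend on $x$. It is $K^q$-multilinear in $g$, and
\[ \langle (t^\beta)\rangle_q=[t]^{m/r},\qquad \langle hg\rangle_q=h^{q^n}\langle g\rangle_q\quad(h\in K). \]
We also use the Cartier operator $\Phi_q\colon K\to K$ of $\eta$. Explicitly, $\Phi_q(g)^q$ is the coefficient of $(x_1\cdots x_n)^{q-1}$ in $g[x]^{(q-1)/r}$. It does not depend on $x$, and $\Phi_{qq'}=\Phi_q\Phi_{q'}$. We shall consider the inequalities
\begin{align}
w(\langle g\rangle_q)&\ge\textstyle\sum_j w(g_j)-mc,\tag{$W_c$}\\
q\,w(\Phi_q(g))&\ge w(g)-(q-1)c.\tag{$F_c$}
\end{align}
The \emph{log discrepancy} of a valuation $u$ of $K$ is
\[ A(u)=\sup_t a_u(t),\qquad a_u(t)=\textstyle\sum_i u(t_i)-u([t])/r, \]
where $t$ runs through all $p$-bases.

\begin{lemma}\label{lem.orth}
Let $u$ be a valuation of $K$.
\begin{enumerate}
\item If $(x^\beta)$ is orthogonal over $K^q$, then $A(u)=a_u(x)$. In particular $A(\ord_E)=1+\ord_E(\eta)/r$ for a prime divisor $E$ on a normal model of $K$.
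\item If $A(u)<\infty$, then for all $q$ and $\eps>0$ there is a $p$-basis with $(x^\beta)$ $\eps$-orthogonal over $K^q$. Moreover $u$ satisfies $(W_c)$ and $(F_c)$ with $c=A(u)$.
\item If $A(u)<\infty$ and $u(K^\times)=\bZ$, then $u$ is divisorial.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(x^\beta)$ is $\eps$-orthogonal, expanding in this basis gives $(W_c)$ and $(F_c)$ with $c=a_u(x)$, up to errors $q^n\eps$ and $\eps$. Taking $g=(t^\beta)$ proves (1). It also reduces (2) to its first assertion.

For that assertion it suffices to work over $K^p$, since we may then descend through $K\supset K^p\supset K^{p^2}\supset\cdots$. Suppose $x_1,\dots,x_i$ are chosen. Let $L=K^p(x_1,\dots,x_i)$ and $a\in K\setminus L$. Complete $x_1,\dots,x_i,a$ to a $p$-basis $t$. Replacing $a$ by $a-b$ with $b\in L$ does not change $[t]$, so $s=\sup_{b\in L}u(a-b)$ is finite. We may thus assume $u(a)\ge s-\eps$.

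Let $b$ be algebraic of degree less than $p$ over the completion $\widehat L$. Since $a^p\in L$, all conjugates of $b$ have the same distance from $a$. Their average lies in $\widehat L$, so $u(a-b)\le s$. Hence $u(a-b)\le\min(u(a),u(b))+\eps$. Factoring polynomials of degree less than $p$, we see that $1,a,\dots,a^{p-1}$ is $p\eps$-orthogonal over $L$. Put $x_{i+1}=a$ and continue. This proves (2).

In (3), take $\eps<1$ to get an orthogonal basis over $K^p$. The residue field then has degree $p^{n-1}$ over its $p$-th powers, so it has transcendence degree $n-1$.
\end{proof}

Call $R$ \emph{closed} if it is stable under all the operations $\langle\ \rangle_q$. We do not require $R$ to be Noetherian. For $f=(f_0,\dots,f_n)$ in $R$ with $f_0\ne0$, put $t_i=f_i/f_0$ and $g_\beta=f_0^{n(q-1)}t^\beta\in R$. Then
\[ \langle(g_\beta)\rangle_q=D(f)^{m/m_0},\qquad\text{where }D(f)=\big(f_0^{2nr}[t]\big)^{m_0/r}. \]
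Taking $q=q_0$ shows that $D(f)\in R$ if $R$ is closed. Consider the conditions, for all $f$,
\begin{align}
w(D(f))&\ge m_0\big(n\,w(f_0)+w(f_1)+\dots+w(f_n)-c\big),\tag{$J_c$}\\
w(D(f))&\ge 2nm_0\min\nolimits_i w(f_i).\tag{$M$}
\end{align}
For a valuation $u$, condition $(J_c)$ says that $A(u)\le c$. Condition $(M)$ implies that $u([t])\ge0$ whenever all $u(t_i)\ge0$.

\begin{proposition}\label{prop.val}
Let $R$ be closed and let $w$ be a finite filtration on $R$.
\begin{enumerate}
\item If $w$ satisfies $(W_c)$ for all large $q$, then $\bar w$ satisfies $(J_c)$. If $w(\langle g\rangle_q)\ge q^n\min w(g_j)$ for all $g$ and $q$, then $\bar w$ satisfies $(M)$.
\item There is a nonzero $h_0\in R$, independent of $w$, with the following property. If $\bar w$ satisfies $(J_c)$ and $0\ne h\in h_0R$, then there is a valuation $u$ of $K$ with
\[ u\ge\bar w\ \text{ on }R,\qquad u(h)=\bar w(h),\qquad A(u)\le c. \]
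If $\bar w$ also satisfies $(M)$, then $u$ may be chosen to satisfy $(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniformly in $\beta$ we have
\[ w(g_\beta)\ge(n(q-1)-|\beta|)\,\bar w(f_0)+\textstyle\sum_i\beta_i\bar w(f_i)-o(q). \]
Insert this into the hypothesis of (1), divide by $m$, and let $q\to\infty$.

For (2), choose a $p$-basis $x$ in $R$ and put $h_0=D(1,x_1,\dots,x_n)$. Given a radical filtration $w'$ and $g$ with $w'(g)<\infty$, define
\[ w'_g(f)=\lim_{N\to\infty}\big(w'(g^Nf)-Nw'(g)\big). \]
This increasing limit is a radical filtration with $w'_g\ge w'$ and $w'_g(gf)=w'(g)+w'_g(f)$. It inherits $(J_c)$ and $(M)$ from $w'$, because $D(gf)=g^{2nm_0}D(f)$.

Consider the radical filtrations $w'\ge\bar w$ which satisfy the required inequalities and $w'(hf)=\bar w(h)+w'(f)$ for all $f$. One of them is $\bar w_h$, and by Zorn's lemma there is a maximal one, $u$. Maximality gives $u_g=u$ whenever $u(g)<\infty$, so $u$ is multiplicative.

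It remains to see that the prime ideal $\mathfrak p=\{u=\infty\}$ is zero. Note that $h_0\notin\mathfrak p$. If $\mathfrak p\ne0$, it contains a nonzero polynomial $g\in k[x]$. Take one of least degree. It is not a $p$-th power, so we may assume $\partial_1g\ne0$. By $(J_c)$ the element $D(1,g,x_2,\dots,x_n)=(\partial_1g)^{m_0}h_0$ lies in $\mathfrak p$. Thus $\partial_1g\in\mathfrak p$, a contradiction.
\end{proof}

\section{A minimizing valuation}\label{sec.min}

Let $X=\Spec R$ be strongly $F$-regular of dimension $n$, and let $\fm\subset R$ be a maximal ideal. By \cite{SS10} there is $\Delta\ge0$ such that $(X,\Delta)$ is strongly $F$-regular and $r(K_X+\Delta)$ is Cartier for some $r$ prime to $p$. After shrinking $X$, choose $\eta$ with divisor $-r\Delta$. Computing in local coordinates on the smooth locus shows that $R$ is closed and stable under $\Phi_q$. Strong $F$-regularity of the pair gives:
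\begin{equation}\label{eq.split}
\text{for every nonzero }h\in R\text{ there are }q\text{ and }a\in R\text{ with }\Phi_q(ah)=1.
\end{equation}
We say that a filtration has \emph{level $c$} if it satisfies $(W_c)$ and $(F_c)$ for all $q$. Fix algebra generators of $R$ lying in $\fm$, and let $R_N$ be the span of the monomials of degree at most $N$ in them.

\begin{lemma}\label{lem.level}
If $w$ has level $c$, then there is a valuation $u\ge w$ with $A(u)\le c$. Moreover there is a constant $c_1$ such that $u(f)\le c_1NA(u)$ for every valuation $u\ge0$ on $R$ and every nonzero $f\in R_N$.
\end{lemma}

\begin{proof}
Iterating \eqref{eq.split} gives $\Phi_{q^j}((ah)^N)=1$ for $N=(q^j-1)/(q-1)$. By $(F_c)$ we get $\bar w(h)\le(q-1)c$. So $w$ is finite, and Proposition \ref{prop.val} applies.

For the second assertion we may assume $A(u)<\infty$. Take a separable Noether normalization $k[x]\subset R$. The bound just proved gives $u([x])=O(A(u))$. For $g\in k[x]$, the definition of $A$ then gives $u(\partial_ig)\ge u(g)-O(A(u))$. A polynomial either has a nonzero partial derivative or is a $p$-th power, so $u(g)=O(A(u)\deg g)$ by induction. Finally, $f$ divides its norm, which has degree $O(N)$.
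\end{proof}

Let $s_N(w)$ be the maximum of $\sum w(e_j)/(N\dim R_N)$ over all bases $(e_j)$ of $R_N$. It is attained by the orthogonal bases. Put
\[ \Psi(w)=\sum_{j\ge1}j^{-2}s_{2^j}(w). \]
On filtrations of finite level, $\Psi$ is finite and strictly increasing in $w$. By Lemma \ref{lem.level} we may fix $\delta>0$ such that $\delta\Psi(u)\le A(u)/2$ for all valuations $u\ge0$ on $R$.

\begin{proposition}\label{prop.min}
There is a valuation $v\ge0$ on $R$ with $v(\fm)\ge1$ and $A(v)<\infty$ such that
\begin{equation}\label{eq.min}
c-A(v)\ \ge\ \delta\big(\Psi(w)-\Psi(v)\big)
\end{equation}
for every filtration $w$ of level $c$ with $w(\fm)\ge1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem.level} it is enough to minimize $A-\delta\Psi$ over the valuations $u\ge0$ with $u(\fm)\ge1$. Let $v_i$ be a minimizing sequence. The numbers $A(v_i)$ are bounded.

Let $k^*$ be a nonprincipal ultrapower of $k$. An element of $R_N\otimes k^*$ is a sequence $(f_i)$ in $R_N$, and we give it the value $\lim v_i(f_i)$ along the ultrafilter. This is a filtration on $R\otimes k^*$ of level $\lim A(v_i)$, and its $\Psi$ equals $\lim\Psi(v_i)$. Choose an orthogonal basis containing a basis of each $R_N\otimes k^*$. It is defined over a countable algebraically closed subfield of $k^*$. Embed this subfield in $k$, over a countable field of definition of $R$, its generators and $\eta$. The transported basis, with the same values, defines a filtration on $R$ with the same level and the same $\Psi$, which is at least $1$ on $\fm$. A valuation dominating it, as in Lemma \ref{lem.level}, is a minimizer.
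\end{proof}

We fix such a $v$, and write $S$ for the graded ring of $R$ with respect to $v$.

\begin{proposition}\label{prop.abh}
The valuation $v$ is Abhyankar.
\end{proposition}

\begin{proof}
Otherwise $n\ge2$ and $S$ has transcendence degree at most $n-1$. Choose a $v$-orthogonal basis of $R$ containing a basis of each $R_N$. Let $k_1\subset k$ be a countable algebraically closed field over which $R$, $\eta$ and this basis are defined, and write $R=R^\circ\otimes_{k_1}k$.

Let $k'=k((\tau^{\bR}))$ be the Hahn series field, with valuation $\val$ and valuation ring $\fo$. By \cite{Kap42} there is a $k_1$-embedding $\gamma\colon R^\circ\to k'$ with $\val\circ\gamma=v$. We regard $\gamma$ as a $k'$-point of $\Spec(R\otimes k')$. It lies in the smooth locus and outside $\Delta$, so the order of vanishing $\ord_\gamma$ satisfies $(W_n)$ and $(F_n)$. Let $\tilde v$ be the extension of $v$ and $\val$ to $R\otimes k'$ for which our basis stays orthogonal. It satisfies $(W_c)$ and $(F_c)$ with $c=A(v)$, and $\val\circ\gamma\ge\tilde v$.

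For $\eps>0$ let $\cF^\lambda\subset R\otimes k'$ be the additive group generated by all $g$ with $\tilde v(g)+\eps\ord_\gamma(g)\ge\lambda$. For $g\in R$ put
\[ w(g)=\sup\{\lambda : g\text{ is the reduction of an element of }\cF^\lambda\cap(R\otimes\fo)\}. \]
Since $\val\circ\gamma\ge\lambda$ on $\cF^\lambda$, we have $w(1)=0$. The operations $\langle\ \rangle_q$ and $\Phi_q$ are additive in each variable and commute with reduction. Hence $w$ is a filtration of level $A(v)+n\eps$, and clearly $w\ge v$. We show that $\Psi(w)$ is too large.

The ring $\{\tilde v\ge0\}/\{\tilde v>0\}$ is $S$, and $\gamma$ reduces to a point $\xi\colon S\to k$. No nonzero homogeneous element defined over $k_1$ vanishes at $\xi$. Let $S_N\subset S$ be the span of the initial forms of elements of $R_N$. The singular locus of $\Spec k[S_N]$ is homogeneous and defined over $k_1$, so $\xi$ is a smooth point of this variety, which has dimension at most $n-1$. On the other hand $\dim S_N=\dim R_N$ grows like $N^n$. So there is a nonzero $\bar f\in S_N\cap\fm_\xi^M$ with $M\ge c_2N^{n/(n-1)}$, where $c_2>0$ is independent of $N$.

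Lift $\bar f$ to $f\in R_N\otimes k'$ with $\tilde v(f)=0$. Every element of $\fm_\xi$ lifts to some $y$ with $\tilde v(y)\ge0$ and $\gamma(y)=0$. Thus $f$ is a sum of products of $M$ such elements, plus an element with $\tilde v>0$. Therefore $f\in\cF^{M\eps}$ for small $\eps$.

Let $\Lambda_N$ be the lattice $\{\tilde v\ge0\}$ in $R_N\otimes k'$. Then
\[ \Lambda=\Lambda_{2N}+\tau^{-M\eps}f\Lambda_N\subset\cF^0, \]
and $f\Lambda_N$ is a direct summand of $\Lambda_{2N}$ because $S$ is a domain. By elementary divisors, $R_{2N}\otimes\fo$ has a basis $(e_j)$ with $\Lambda=\bigoplus\tau^{-\lambda_j}\fo e_j$. Comparing the determinants of $\Lambda$ and $\Lambda_{2N}$ gives
\[ \textstyle\sum\lambda_j=2N\dim R_{2N}\cdot s_{2N}(v)+M\eps\dim R_N. \]
As $e_j\in\cF^{\lambda_j}$, we obtain $s_{2N}(w)-s_{2N}(v)\ge c_3\eps N^{1/(n-1)}$ with $c_3>0$ independent of $N$. For $2N=2^j$, inequality \eqref{eq.min} now gives $n\ge\delta c_3j^{-2}N^{1/(n-1)}$. This fails for large $j$.
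\end{proof}

\section{The associated graded ring}

Let $\kappa$ be the residue field of $v$ and let $d$ be its transcendence degree. We use local uniformization of Abhyankar valuations \cite[Theorem 1.1]{KK05}. It gives a regular local ring $O$ with $R\subset O\subset K$, essentially of finite type and dominated by $v$, whose residue field is $\kappa$ and which has regular parameters $y_1,\dots,y_{n-d}$ whose values are a basis of the value group.

Choose $z_1,\dots,z_d\in O$ lifting a $p$-basis of $\kappa$. They determine an isomorphism $\widehat O=\kappa[[y]]$. The initial form $\ini f$ of $f=\sum f_ay^a$ is its term of least value. So $S\subset\kappa[y]$ is a graded subring with fraction field $K_0=\kappa(y)$. By a \emph{homogeneous} element of $K_0$ we mean one of the form $\varphi y^a$ with $\varphi\in\kappa$.

The tuple $x=(z,y)$ is a $p$-basis of both $K$ and $K_0$, and $(x^\beta)$ is $v$-orthogonal. Let $\eta_0$ be the form on $K_0$ with $(dx)^r/\eta_0=\ini[x]$, and let $A_0$ be the corresponding log discrepancy. By orthogonality, $\langle\ini g\rangle_q$ is either $\ini\langle g\rangle_q$ or $0$. Hence \emph{$S$ is closed} with respect to $\eta_0$.

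We need two more observations. First, for every valuation $u$ of $\kappa$ there is a constant $c_u$ with
\begin{equation}\label{eq.eis}
u(f_a)\ge-c_u|a|\qquad\text{for all }f\in R\text{ and all }a.
\end{equation}
Indeed, $O$ lies in the henselization of $\kappa[y]_{(y)}$, so its elements are $u$-adically convergent power series. This gives \eqref{eq.eis} for the generators of $R$, which have no constant term, and hence for all of $R$.

Second, put $\Jac(f_0,\dots,f_n)=\det(f_j,\ x_1\partial_1f_j,\dots,x_n\partial_nf_j)_j$. In $K$ as well as in $K_0$,
\begin{equation}\label{eq.jac}
a_u(f_1/f_0,\dots,f_n/f_0)=\textstyle\sum_{j=0}^nu(f_j)-u(\Jac f)+a_u(x).
\end{equation}
Call a valuation of $K_0$ \emph{graded} if $u(\sum\varphi_ay^a)=\min u(\varphi_ay^a)$. As $\Jac$ is multilinear, \eqref{eq.jac} shows that $A_0$ of a graded valuation can be computed with homogeneous $p$-bases. So any valuation of $K_0$ can be replaced by the graded one with the same values on homogeneous elements, without increasing $A_0$.

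\begin{proposition}\label{prop.stable}
For every nonzero homogeneous $h\in S$ there is $c_h>0$ such that $u(h)\le c_hA_0(u)$ for every valuation $u$ of $K_0$ which is nonnegative on $S$.
\end{proposition}

\begin{proof}
We may assume that $u$ is graded and $A_0(u)<\infty$. By \eqref{eq.eis}, for small $\eps>0$ the formula
\[ w_\eps(f)=\min_a\big(v(y^a)+\eps u(f_ay^a)\big) \]
defines a valuation with $w_\eps\ge(1-O(\eps))v$ on $R$. For each fixed $f\in K^\times$ we have $w_\eps(f)=v(f)+\eps u(\ini f)$ once $\eps$ is small. In particular $w_\eps(\fm)\ge1$, and $a_{w_\eps}(x)=A(v)+\eps a_u(x)$.

Expand $\Jac f$ term by term and apply \eqref{eq.jac} in $K_0$. We get
\[ w_\eps(\Jac f)\ge\textstyle\sum w_\eps(f_j)-\eps\big(A_0(u)-a_u(x)\big). \]
By \eqref{eq.jac} in $K$, it follows that $A(w_\eps)\le A(v)+\eps A_0(u)$.

The quotients $(s_N(w_\eps)-s_N(v))/\eps$ are bounded below uniformly in $N$. As $\eps\to0$, their lower limit is at least $\sum u(\ini e_i)/(N\dim R_N)\ge0$, for any $v$-orthogonal basis $(e_i)$ of $R_N$. For some $N=2^j$ depending only on $h$, we can arrange $\ini e_1=h$. Now \eqref{eq.min} and Fatou's lemma give $A_0(u)\ge\delta j^{-2}u(h)/(N\dim R_N)$.
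\end{proof}

By a \emph{facet} we mean a graded divisorial valuation $u=\ord_E$ of $K_0$ which is nonnegative on $S$ and has $A_0(u)\le1$. The last condition says that $\eta_0$ has no zero along $E$. Hence the valuation ring of a facet is closed.

We can choose a smooth affine variety $Z_0$ with function field $\kappa$ such that $S\subset\cO(Z_0)[y]$ and $\eta_0$ is a generator on $Z_0\times\mathbb G_m^{n-d}$. Indeed, take a small open subset of the centre of $v$ on a smooth model with local ring $O$. Each prime divisor $E\subset Z_0$ gives a facet $E\times\mathbb G_m^{n-d}$.

\begin{lemma}\label{lem.facets}
There are only finitely many other facets.
\end{lemma}

\begin{proof}
Choose a homogeneous $h\in S$ with $S[1/h]\supset\cO(Z_0)[y^{\pm1}]$. A facet with $u(h)=0$ has a centre on $Z_0\times\mathbb G_m^{n-d}$, and $A_0(u)\le1$ forces this centre to be a divisor. So it is one of those just listed.

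Suppose there are distinct facets $u_1,u_2,\dots$ with $u_i(h)\ge1$. By Proposition \ref{prop.stable} their values on any element of $K_0^\times$ are bounded. Their limit $u$ along an ultrafilter is therefore a nontrivial integer-valued valuation, with $0<A_0(u)\le1$. By Lemma \ref{lem.orth}(3) it is $b\ord_E$ for a prime divisor $E$.

Take a smooth affine model on which $E$ is smooth, is cut out by a function $t_1$, and contains the zeros and poles of $\eta_0$. For infinitely many $i$, the valuation $u_i$ has its centre on $E$ and $u_i(t_1)=b$. If this centre were not the generic point of $E$, a local $p$-basis containing $t_1$ and a second parameter at the centre would give $A_0(u_i)\ge A_0(u)+1>1$. Thus $u_i=u$ for infinitely many $i$, a contradiction.
\end{proof}

\begin{proposition}\label{prop.model}
Suppose $d\ge1$. There are a normal projective variety $Z$ with function field $\kappa$ and an effective Cartier divisor $B$ on $Z$, with $U=Z\setminus B$ smooth, such that the following hold.
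\begin{enumerate}
\item There are invertible $\cO_U$-modules $\cL_a\subset\kappa y^a$, for $a\in\bZ^{n-d}$, with $\cL_0=\cO_U$. Their direct sum is a sheaf of algebras which contains $S$ and is stable under $\langle\ \rangle_q$. The divisor of $y^a$, as a rational section of $\cL_a$, is supported on a fixed divisor and has coefficients $O(|a|)$.
\item If $H$ is very ample and $t\gg0$, then $H^0(U,jH)=H^0(Z,j(H+tB))$ for all $j\ge1$.
\end{enumerate}
One can choose $Z$ to dominate any given proper model of $\kappa$.
\end{proposition}

\begin{proof}
A facet restricts to a trivial or a divisorial valuation of $\kappa$. By Lemma \ref{lem.facets} there is a normal projective model on which all the divisorial ones are divisors. Let $U$ be a smooth open subset whose prime divisors are exactly these. Blowing up the complement and normalizing gives $Z$ and $B$. Define $\cL_a$ by requiring $u\ge0$ for all facets $u$ lying over divisors of $U$. Then (1) is clear.

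For (2), take $H$ effective. Only finitely many facets lie over components of $H$. So there is a homogeneous $h\in S$ of nonzero degree such that $u(h)>0$ for each of them, and $S[1/h]\supset\cO(U\setminus H)$. There is then an integer $b$ with the following property. For all $j$ and all nonzero $\varphi\in H^0(U,jH)\subset\kappa$, every facet is nonnegative on $\psi=h^{bj}\varphi$. Write $\psi=f/h^\lambda$ with $f\in S$ and $\lambda\ge0$.

Let $w$ be the $h$-adic filtration of $S$. It is finite, since $h$ has nonzero degree. It satisfies $(W_2)$, since powers of $h^q$ can be taken out of each entry of $\langle\ \rangle_q$. It also satisfies $w(\langle g\rangle_q)\ge q^n\min w(g_j)$. For each $N$, Proposition \ref{prop.val} thus gives a valuation $u\ge\bar w$ which satisfies $(M)$ and $u(f^Nh_0)=\bar w(f^Nh_0)$.

\begin{claim}
On homogeneous elements, $u$ is a positive multiple of a facet.
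\end{claim}

\begin{proof}[Proof of claim]
Replace $u$ by the associated graded valuation, and let $t$ be a homogeneous $p$-basis. By $(M)$ we have $a_u(t)\le\sum u(t_i)$ if all $u(t_i)\ge0$. The number $a_u(t)$ depends only on $dt/(t_1\cdots t_n)$ up to a scalar. So it is unchanged if we multiply the $t_i$ by $p$-th powers, or make a monomial substitution that is invertible modulo $p$.

If the value group is dense, we can make all $u(t_i)$ nonnegative and arbitrarily small. Then $A_0(u)\le0$, which contradicts Proposition \ref{prop.stable} because $u(h)\ge1$. So the value group is $\bZ$ after rescaling. We can now arrange that $(u(t_i))$ is $(1,0,\dots,0)$ or zero. Hence $A_0(u)\le1$, and $u$ is divisorial by Lemma \ref{lem.orth}(3).
\end{proof}

By the claim, $u(f)\ge\lambda u(h)\ge\lambda$. So $\bar w(f^Nh_0)\ge N\lambda$ for all $N$. Let $E$ be a component of $B$. By \eqref{eq.eis}, for $c\gg0$ the graded valuation $\nu(\varphi' y^a)=\ord_E\varphi'+c\sum a_i$ is nonnegative on $S$ and positive on $h$. Then $\nu\ge\nu(h)\bar w$ on $S$. Letting $N\to\infty$ gives $\nu(f)\ge\lambda\nu(h)$, that is, $\ord_E\varphi\ge-b\nu(h)j$. This proves (2).
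\end{proof}

\section{Slopes on purely inseparable models}

In this section and the next we assume $d\ge1$. Proposition \ref{prop.model}(2) lets us treat $U$ as if it were complete. Fix $P=H+tB$ as in that statement.

By \cite{Cut15}, the volume function is differentiable on the big cone. For a Cartier divisor $M$ on a normal projective modification of $Z$, put
\[ \deg M=\frac1d\,\frac{\partial}{\partial s}\Big|_{s=0}\vol(P+sM). \]
This is linear in $M$ and nonnegative on effective divisors. For nef $M$ it is the supremum of $Q^{d-1}\cdot M$ over nef $\mathbb Q$-divisors $Q\le P$ on modifications.

Adding an effective divisor that is exceptional or lies over $B$ does not change $\vol(P)$. So $\deg M$ depends only on the Weil divisor induced on $U$, and this defines the degree of a coherent sheaf on $U$.

For a prime divisor $E\subset U$ we have
\begin{equation}\label{eq.discrete}
\deg E\ge H^{d-1}\cdot\overline E\ge1.
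\end{equation}
To see this, take a section of some $bH$ vanishing to order one along $E$. Multiplying its powers by lifts of sections from $\overline E$ gives, for small $s$ and large $j$,
\[ h^0(U,jH)-h^0(U,jH-\lceil sj\rceil E)\ge\textstyle\sum_{i<sj}h^0(\overline E,(j-bi)H). \]
Now let $j\to\infty$ and then $s\to0$.

From now on an \emph{inseparable model} is a field $L$ with $\kappa^{p^e}\subset L\subset\kappa^{1/p^e}$ for some $e$. It defines a normal variety $U_L$ homeomorphic to $U$. A \emph{sheaf on $L$} is a coherent sheaf on $U_L$, considered only in codimension one. We write $\cO_L$, $\Omega_L$, $T_L$ for the usual ones, and we suppress pullbacks to larger inseparable models. Degrees are normalized to be invariant under these pullbacks, so the Frobenius pullback $\Fr^*$ multiplies them by $p$. For $L\subset L'\subset L^{1/p}$ there is an exact sequence of locally free sheaves \cite{Eke87}
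\begin{equation}\label{eq.four}
0\to\Fr^*\Omega_{L'/L}\to\Omega_L\to\Omega_{L'}\to\Omega_{L'/L}\to0.
\end{equation}

Subsheaves are always allowed to be defined over a larger inseparable model. A torsion-free sheaf $\cE$ on $\kappa$ extends to a subbundle of some $\cO(H')^{\oplus N}$ on a modification of $Z$, with $H'$ ample. A saturated subsheaf of rank $i$ then has first Chern class $iH'-M$, with $M$ a nef $\mathbb Q$-divisor on a further modification. So the degrees of subsheaves of rank $i$ have a finite supremum.

At a vertex of the concave envelope of these suprema, a saturated subsheaf of nearly maximal degree is unique, as one sees by forming sums and intersections. Hence $\cE$ has a Harder--Narasimhan filtration. Its slopes are called the \emph{slopes} of $\cE$, and the extreme ones are $\lmin$ and $\lmax$. By Frobenius, the same applies to sheaves on any $L$. The sum $\deg^+\cE$ of the positive slopes, counted with multiplicity, is the largest degree of a subsheaf. It is subadditive in exact sequences. We use the same notation for bundles on a curve, where $\lmin>0$ means ampleness.

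\begin{lemma}\label{lem.curves}
Let $\cE_1,\dots,\cE_s$ be vector bundles on a modification of $Z$, and let $\eps>0$. There are a further normal projective modification $V$ and a generic complete intersection curve $C$ of very ample divisors on $V$, of arbitrarily large degree, such that for some $b>0$
\[ |\,b\lmin(\cE_i|_C)-\lmin(\cE_i)\,|<\eps\qquad\text{for all }i. \]
\end{lemma}

\begin{proof}
By Fujita approximation \cite{Tak07}, choose an ample $\mathbb Q$-divisor $Q\le P$ on some $V$, with $Q^d$ close to $\vol(P)$. Let $M$ be nef on a modification of $V$, with $\deg M=1$. Siu's inequality and the concavity of $\vol^{1/d}$ \cite{LM09} give
\[ Q^d-d\sigma\,Q^{d-1}\cdot M\le\vol(P-\sigma M)\le\vol(P)-d\sigma+O(\sigma^2) \]
for small $\sigma>0$, uniformly in $M$. So for any $\eps'>0$ we can arrange that
\[ (1-\eps')\deg M\le Q^{d-1}\cdot M\le\deg M \]
for all nef $M$. By the description of subsheaves above, the slopes for $\deg$ are close to the slopes for the polarization $Q$.

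Embed $V$ by a multiple $\cO(1)$ of $Q$, and let $C$ be the generic curve cut out by $d-1$ forms of degree $a$. It is the generic fibre of an incidence variety $I$ over the space of forms. The bundle $T_I|_C$ is an extension of $T_V|_C$ by a quotient of a sum of syzygy bundles of $\cO_{\bP}(a)$, and these syzygy bundles are globally generated after twisting by $\cO(1)$. Hence $\lmax(\Omega_I|_C)\le c\deg_C\cO(1)$ with $c$ independent of $a$.

The proof of Lemma \ref{lem.descent} below applies on $C$, where additivity of $\lmin$ under tensor products is classical. It shows that a Harder--Narasimhan step with gap greater than $c\deg_C\cO(1)$ is defined over $k(I)$. So for any bundle $\mathcal W$ on $C$, the ordinary minimal slope exceeds $\lmin(\mathcal W)$ by at most $c\rk(\mathcal W)\deg_C\cO(1)$.

Apply this to $\mathcal W=\Fr^{e*}\cE_i|_C$, taking first $e$ and then $a$ large. By the Mehta--Ramanathan theorem (\cite{MR82}, and \cite{Lan24} for normal varieties), the ordinary Harder--Narasimhan filtration of $\Fr^{e*}\cE_i$ restricts to that of $\mathcal W$. Dividing by $p^ea^{d-1}$ gives the required lower bound for $\lmin(\cE_i|_C)$. The upper bound follows by restricting quotients to $C$.
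\end{proof}

In particular $\lmin$ and $\lmax$ are additive under tensor products. The \emph{gap} of a Harder--Narasimhan step $\cP\subset\cE$ is $\lmin(\cP)-\lmax(\cE/\cP)$.

\begin{lemma}\label{lem.descent}
Let $\cE$ be a sheaf on $L$, and let $\cP\subset\cE$ be a step with gap $g$ which is not defined over $L$. Let $\zeta$ be its tuple of affine Grassmannian coordinates, and let $a\ge1$ be minimal with $\zeta^{p^a}\in L$. Put $L'=L(\zeta^{p^{a-1}})$. Then $\lmin(\Omega_{L'/L})\ge g$ and $\lmax(\Omega_L)\ge pg$.
\end{lemma}

\begin{proof}
The subsheaf $\cP'=\Fr^{(a-1)*}\cP$ of $\cE'=\Fr^{(a-1)*}\cE$ is defined over $L'$. Its second fundamental form for the canonical connection relative to $L$ is a linear map $\cP'\otimes(\cE'/\cP')^\vee\to\Omega_{L'/L}$. Generically the image is spanned by the differentials of the generators $\zeta^{p^{a-1}}$, so it has full rank. This gives the first inequality. The second follows from \eqref{eq.four}.
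\end{proof}

\section{Foliations and positivity of the tangent sheaf}

\begin{proposition}\label{prop.positive}
There is an inseparable model $L$ with $\lmin(T_L)>0$.
\end{proposition}

\begin{proof}
Let $l$ be the largest integer with the following property: for some $M_1$, there are inseparable models with $\deg^+\Omega_L\le M_1$ on which the $l$-th largest slope of $T_L$ is arbitrarily large. Put $l=0$ if there is none. If $l=d$ we are done, so suppose $l<d$. By the choice of $l$,
\begin{equation}\label{eq.bounded}
\text{the $(l+1)$-st slope of $T_L$ is bounded above in terms of }\deg^+\Omega_L.
\end{equation}
We first construct a fibration with positive relative tangent sheaf. We then make the cotangent sheaf of its base almost nef, and deduce a contradiction to Proposition \ref{prop.stable}.

\begin{claim}\label{clm.fibration}
There are an inseparable model $L_0\subset\kappa$ and a subfield $F\supset k$ such that $L_0/F$ is separable of transcendence degree $l$, the fields $L_e=FL_0^{p^e}$ have intersection $F$, and all slopes of all the sheaves $T_{L_e/F}$ are positive.
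\end{claim}

\begin{proof}[Proof of claim]
If $l=0$, take $F=L_0=\kappa$. Otherwise fix $M_1$ as in the definition of $l$, let $M_0\ge1$ be the corresponding bound in \eqref{eq.bounded}, and put $M=dM_0+M_1$. Choose $L_0$ with $\deg^+\Omega_{L_0}\le M_1$ whose tangent sheaf has $l$ slopes greater than $M$.

The corresponding step $\cG_0$ is defined over $L_0$ by Lemma \ref{lem.descent}. The Lie bracket and the $p$-th power induce linear maps from $\cG_0\otimes\cG_0$ and $\Fr^*\cG_0$ to $T_{L_0}/\cG_0$, and these vanish for slope reasons. So $\cG_0$ is a foliation. Let $L_1$ be its field of constants. By \eqref{eq.four} there is an exact sequence
\[ 0\to T_{L_0}/\cG_0\to T_{L_1}\to\Fr^*\cG_0\to0, \]
and hence $\deg^+\Omega_{L_1}\le M_1$.

Let $\cG_1\subset T_{L_1}$ be the part with slopes greater than $M_0$. It has rank at most $l$. The cokernel of $T_{L_0}/\cG_0\to T_{L_1}/\cG_1$ has degree at most $dM_0+M_1=M$. It is also the cokernel of $\cG_1\to\Fr^*\cG_0$, so it is torsion. Thus $\cG_1$ has rank $l$, and $\lmin(\cG_1)\ge p\lmin(\cG_0)-M>M$. We can therefore repeat the construction, obtaining $L_0\supset L_1\supset\cdots$ with foliations $\cG_e$.

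The sheaves $T_{L_e}/\cG_e$ form an increasing chain of lattices on $L_0$, of bounded degree. By \eqref{eq.discrete} the chain stabilizes, and after renumbering it is constant. Then $\Omega_{L_0/L_e}=\cG_0^\vee$ for all $e\ge1$. Choose $t_1,\dots,t_l\in L_0$ whose differentials generically span $\cG_0^\vee$. Since $[L_0:L_e]=p^{el}$, the monomials $t^\beta$ with $\beta_i<p^e$ are a basis of $L_0$ over $L_e$.

Filter $\cO_{L_0}\otimes_{\cO_{L_e}}\cO_{L_0}$ by powers of the diagonal ideal. The $j$-th graded piece is a truncated symmetric power of $\cG_0^\vee$, of rank at most $(j+1)^{l-1}$. Its slopes are at most $-jM$. Indeed, a truncated symmetric power of a semistable sheaf is a quotient of the tensor power with the same slope, so it is semistable; now use the Harder--Narasimhan filtration of $\cG_0^\vee$.

Let $H_0$ be very ample on a projective closure of $U_{L_0}$, and view $V_N=H^0(NH_0)$ inside $L_0$. The image of $V_N\otimes\cO_{L_0}$ in $\cO_{L_0}\otimes_{\cO_{L_e}}\cO(NH_0)$ has nonnegative degree, and its rank is $\dim_{L_e}L_eV_N$. If $r_j$ are the ranks of its graded pieces, then
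\[ \textstyle\sum_j r_j\,(N\deg H_0-jM)\ge0. \]
So at least half of the rank comes from indices $j=O(N)$, and $\dim_{L_e}L_eV_N=O(N^l)$ uniformly in $e$.

Put $F=\bigcap L_e$. The spaces of $L_e$-linear relations among a basis of $V_N$ stabilize, so they are eventually defined over $F$. Hence $\dim_FFV_N=O(N^l)$, and $L_0/F$ has transcendence degree at most $l$. Equality holds because the $t_i$ are algebraically independent over $F$.

The bases $t^\beta$ show that $L_{e+1}$ and $L_0^p$ are linearly disjoint over $L_e^p$. So the $L_0^p$-linear relations among elements of $F$ are defined over every $L_e^p$, hence over $F^p$. Thus $L_0/F$ is separable, and $L_e=FL_0^{p^e}$ by comparing degrees. Finally, applying a power of Frobenius moves $L_0$ into $\kappa$.
\end{proof}

Call a finitely generated field $F'$ a \emph{base} if it has the same perfection as $F$, and put $L_e(F')=F'L_0^{p^e}$. For large $e$ this is separable over $F'$, and $L_{e+1}(F')$ is the field of constants of $\cT_e(F')=T_{L_e(F')/F'}$.

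\begin{claim}\label{clm.split}
For every base $F'$ and $e\gg0$ there is a splitting
\[ \Omega_{L_e(F')}=\cN(F')\oplus\cT_e(F')^\vee, \]
whose summands are generically spanned by $dF'$ and $dL_0^{p^e}$. The sheaf $\cN(F')$ is independent of $e$ up to pullback. We have $\cT_{e+1}(F')=\Fr^*\cT_e(F')$, and its slopes are positive. If $F'\subset F''\subset F'^{1/p}$ and $\cE=\Omega_{L_e(F'')/L_e(F')}$, there is an exact sequence
\begin{equation}\label{eq.base}
0\to\Fr^*\cE\to\cN(F')\to\cN(F'')\to\cE\to0.
\end{equation}
\end{claim}

\begin{proof}[Proof of claim]
Let $\cN_e\subset\Omega_{L_e(F')}$ be the annihilator of $\cT_e(F')$. These sheaves form a decreasing chain of lattices. They all contain the pullback of the differentials of a projective model of $F'$, which has full rank. So the chain stabilizes. From then on $\cN_{e+1}$ splits the sequence
\[ 0\to\Fr^*\cT_e(F')^\vee\to\Omega_{L_{e+1}(F')}\to\cN_e\to0. \]
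The map $\Omega_{L_e(F')}\to\Omega_{L_e(F'')}$ respects the summands, and it is generically bijective on the second ones. Its cokernel is locally free, so it is bijective on them. With \eqref{eq.four} this gives \eqref{eq.base}. It also shows that $\cT_e$ does not depend on the base for large $e$, which gives positivity.
\end{proof}

\begin{claim}\label{clm.chain}
For every $\theta>0$ there are bases $F=F_0,\dots,F_s$ with $\lmin(\cN(F_s))\ge-\theta$ such that, for each $i$, one of the following holds:
\begin{enumerate}
\item $F_{i+1}\subset F_i$;
\item $F_i\subset F_{i+1}\subset F_i^{1/p}$, and the sheaf $\cE$ in \eqref{eq.base} has positive slopes.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim]
Suppose that $\cN(F_i)^\vee$ has a slope greater than $\theta$. Then it has a nonzero step $\cP$, possibly the whole sheaf, such that both $\lmin(\cP)$ and the gap of $\cP$ are at least $\theta/d$. Generically $\cP$ is a subspace of a scalar extension of $\operatorname{Der}_k(F_i)$.

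This subspace is defined over the perfection of $F$. Indeed, suppose it is defined over $L_e(F_i)^{1/p^a}$ with $e$ large. Its second fundamental form relative to $L_{e+1}(F_i)^{1/p^a}$ vanishes, because the relative tangent sheaf has positive slopes. So it descends to that field, and by induction to the intersection over all $e$.

Suppose $\cP$ is not defined over $F_i$. Enlarge $F_i$ to $F_{i+1}$ as in Lemma \ref{lem.descent}. Then $\lmin(\cE)\ge\theta/d$. By \eqref{eq.base}, both $\deg\cN$ and $\deg^+\cN$ drop by at least $(p-1)\deg\cE$.

Suppose $\cP$ is defined over $F_i$. For large $e$, the sheaf $\cT_e(F_i)\oplus\cP$ is a Harder--Narasimhan step of the tangent sheaf with positive slopes, hence a foliation. Its derivations that kill $L_0^{p^e}$ are exactly those in $\cP$. So $\cP$ is a foliation on $F_i$, and we let $F_{i+1}$ be its field of constants. By \eqref{eq.base} with $\cE=\cP^\vee$, the number $\deg\cN$ drops by $(p-1)\deg\cP$, and $\deg^+\cN$ does not increase.

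Throughout this process $\deg^+\Omega_{L_e(F_i)}=\deg^+\cN(F_i)$ stays bounded. The $l$ slopes of $\cT_e(F_i)$ tend to infinity with $e$. So \eqref{eq.bounded} bounds the slopes of $\cN(F_i)^\vee$ from above, independently of $i$. Each step raises $\deg\cN(F_i)^\vee$ by at least $\theta/d$, so the process stops.
\end{proof}

We now turn these slopes into a filtration of $S$. For an inseparable model $L\subset\kappa$ and $g\in S$ homogeneous of degree $a$, put
\[ w_L(g)=\sup\lmin(\cA), \]
where $\cA$ runs through the coherent $\cO_L$-submodules of $\cL_a$ whose generic fibre contains $g$. For $g\ne0$ we have $0\le w_L(g)\le\deg\cL_a=O(|a|)$. Extend $w_L$ to $S$ by taking the minimum over homogeneous components. Sums and products of submodules show that $w_L$ is a finite filtration.

If $L\subset L'$, extension of scalars gives $w_L\le w_{L'}$. If moreover $L'\subset L^{1/p}$, then
\begin{equation}\label{eq.restrict}
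w_L\ge w_{L'}+d(p-1)\min\big(0,\lmin(\Omega_{L'/L})\big).
\end{equation}
This is because $\cO_{L'}\otimes_{\cO_L}\cA$ is filtered by quotients of $\Omega_{L'/L}^{\otimes j}\otimes\cA$ with $j\le d(p-1)$.

For a base $F'\subset\kappa$, let $w^{F'}$ be the decreasing limit of the $w_{L_e(F')}$. Taking $p$-th powers of submodules gives $w^{F'^p}(g^p)\ge p\,w^{F'}(g)$. Together with monotonicity in $F'$, this shows that the radical filtration $\bar w$ attached to $w^{F'}$ is the same for all bases.

Fix $\theta$ and a chain as in Claim \ref{clm.chain}. Choose $b$ with $F_s^{p^b}\subset\kappa$, and let $w$ be the filtration of this base. For large $q$ we have
\[ w\ \ge\ w^{F^q}\ \ge\ w^{F_s^q}\ \ge\ w-d\theta q. \]
The first inequality is monotonicity. For the second, follow the chain $F_i^q$, using monotonicity in case (1) and \eqref{eq.restrict} in case (2). For the third, apply \eqref{eq.restrict} to the inclusions $F_s^{p^{j+1}}\subset F_s^{p^j}$. There the relative cotangent sheaf is $\cN(F_s^{p^j})$, whose slopes are at least $-p^j\theta$.

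For large $e$ we have $L_e(F^q)\subset\kappa^q$, so $\langle\ \rangle_q$ is multilinear over $L_e(F^q)$. By Proposition \ref{prop.model}(1), the filtration $w^{F^q}$ therefore satisfies $(W_0)$ for this $q$. Consequently
\[ w(\langle g\rangle_q)\ge\textstyle\sum w(g_j)-d\theta q^{n+1}\ge\sum w(g_j)-4d\theta m. \]
By Proposition \ref{prop.val}(1), $\bar w$ satisfies $(J_{4d\theta})$. As $\theta$ is arbitrary, it satisfies $(J_0)$. Proposition \ref{prop.val}(2) now gives a valuation $u\ge\bar w$ with $A_0(u)\le0$. By Proposition \ref{prop.stable}, $\bar w$ vanishes on all nonzero homogeneous elements of $S$.

Since $l<d$, there is a nonconstant $\varphi\in F$. Write $\varphi=g_1/g_0$ with $g_0,g_1\in S$ homogeneous. For $L=L_e(F)$, the module $\cO_Lg_0+\cO_Lg_1$ has rank one, and its degree is that of the polar divisor of $\varphi$ on $U$. This divisor is nonzero, being linearly equivalent to a general fibre of $\varphi$. By \eqref{eq.discrete} we get $\bar w(g_0)\ge w^F(g_0)\ge1$, a contradiction.
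\end{proof}

\section{Fundamental groups of modifications}

\begin{proposition}\label{prop.sc}
The variety $Z$ of Proposition \ref{prop.model} is simply connected.
\end{proposition}

\begin{proof}
Take $L$ as in Proposition \ref{prop.positive}. Let $Z_L$ be the corresponding normal projective variety. It is universally homeomorphic to $Z$, so it has the same \'etale covers. If $d=1$, then $B=0$ and $Z_L=\bP^1$. Assume $d\ge2$, and suppose that $Z_L$ has a connected Galois \'etale cover with group $G\ne1$.

We first construct a free curve. Choose a projective variety, birational to some $U_{\kappa^{1/p^e}}$ and mapping to $Z_L$, on which two conditions hold. The pullback of $\Omega_{Z_L}$ modulo torsion is locally free, with dual $\cT$. The $d$-th Fitting ideal of $\Omega_{Z_L}$ becomes the ideal of a Cartier divisor $J$. Then $\deg J=0$, because $Z_L$ is smooth in codimension one. By Lemma \ref{lem.curves} and openness of ampleness, there is a smooth complete intersection curve $C$ over $k$, of genus at least $3$ and not contained in $J$, on which $\cT(-J)$ is ample. The cover stays connected over $C$, by the connectedness of ample divisors.

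The curve may still pass through singular points of $Z_L$. Choose a general map $C\to\bP^1$ of large degree. Then $C\to Z_L\times\bP^1$ is an embedding near the images of the points of $J|_C$, and it is \'etale over $\bP^1$ at these points. At such a point, the multiplicity of $J|_C$ is N\'eron's defect of smoothness. Blowing up the image point lowers this defect by at least one \cite[3.3, Proposition 5]{BLR90}. A derivation along $C$ extends to the blow-up after multiplication by a uniformizer. After finitely many blow-ups we obtain a projective variety $W\to Z_L\times\bP^1$ and a map from $C$ to its smooth locus with
\[ (\cT\oplus T_{\bP^1})(-J)|_C\subset T_W|_C. \]
Thus $T_W|_C$ is ample.

Pull the cover back to $W$. Replace $W$ and $C$ by the intermediate covers belonging to a subgroup of $G$ of prime order $\ell$. We now have a class in $H^1(W,\bZ/\ell)$ which is nonzero on $C$. After composing with a power of Frobenius we may assume $H^1(C,T_W|_C)=0$. The map to $W$ then extends over every small deformation of $C$. Hence there is a finitely generated extension $k''$ of the function field of $M_g$ over which the generic curve of genus $g=g(C)$ maps to $W$, and the pullback $\xi$ of our class is geometrically nonzero.

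Take a discrete valuation of $k''$ at which this curve has, after a finite extension, stable reduction $C_0$. The map to $W$ extends to a blow-up of a regular semistable model. By purity, $\xi$ comes from $H^1(C_0,\bZ/\ell)$. If $\ell=p$, choose the valuation so that $C_0$ is a chain of supersingular elliptic curves. Then this group is zero, a contradiction.

If $\ell\ne p$, choose $C_0$ irreducible and rational. Then this group gives a proper subspace of $H^1$ of the geometric generic curve. The monodromy group of $M_g$ modulo $\ell$ is $\operatorname{Sp}_{2g}(\bZ/\ell)$ \cite[\S5]{DM69}, which is transitive on nonzero vectors. So, after enlarging $k''$ to contain the level-$\ell$ function field, we can choose the valuation so that $\xi$ lies outside that subspace. This is again a contradiction.
\end{proof}

\begin{theorem}\label{thm.main}
Let $X$ be a strongly $F$-regular variety over an algebraically closed field of characteristic $p>0$, and let $f\colon Y\to X$ be proper and birational with $Y$ normal. Then $\piet(Y)\to\piet(X)$ is an isomorphism.
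\end{theorem}

\begin{proof}
The map is surjective because $X$ is normal and $f$ is birational. Let $Y'\to Y$ be a connected Galois \'etale cover with group $G$ and function field $K'$, and let $X'$ be the normalization of $X$ in $K'$. It suffices to show that $G$ acts freely on the closed points of $X'$. For then $X'\to X$ is \'etale and $Y'=Y\times_XX'$.

We may extend $k$ so that it is uncountable, and work near a closed point $\fm$ of $X=\Spec R$, in the setting of Section \ref{sec.min}. Write $X'=\Spec R'$. Since $f$ is an isomorphism over the codimension one points of $X$, the map $X'\to X$ is \'etale in codimension one. So $R'$ is closed and stable under $\Phi_q$, for the pullback of $\eta$. It satisfies \eqref{eq.split}, since every nonzero element of $R'$ divides a nonzero element of $R$. Thus Lemma \ref{lem.level} applies to $R'$.

Let $v$ be the valuation of Proposition \ref{prop.min}. The closure of its centre on $Y$ is proper over $k$. Choose $Z$ dominating this closure, with $Z$ a point if $d=0$. By Proposition \ref{prop.sc}, the cover $Y'\to Y$ becomes trivial over $Z$. Hence $v$ splits completely in $K'$. In other words, $G$ acts simply transitively on the extensions of $v$, and they have the same value group and residue field as $v$. By Lemma \ref{lem.orth}(1), each of them has log discrepancy $A(v)$.

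Let $v_0$ and $v_1$ be extensions of $v$ centred at the same point of $X'$. We must show that $v_0=v_1$. For $0<s<1$ and $g\in R'$, let $w_s(g)$ be the supremum of all $\lambda$ such that $g$ is a sum of elements of $R'$ on which $(1-s)v_0+sv_1\ge\lambda$. We have $w_s(1)=0$, because the two centres agree. By additivity of $\langle\ \rangle_q$ and $\Phi_q$, the function $w_s$ is a filtration of level $A(v)$. So there is a valuation $u_s\ge w_s$ with $A(u_s)\le A(v)$.

The restriction of $u_s$ to $R$ is at least $v$, and it has log discrepancy at most $A(v)$. By \eqref{eq.min} and the strict monotonicity of $\Psi$, it equals $v$. Thus $u_s$ is a conjugate of $v_0$. Some conjugate $\sigma v_0$ occurs for arbitrarily small $s$, so $\sigma v_0\ge v_0$ on $R'$. As $\sigma$ has finite order, $\sigma v_0=v_0$. Therefore $v_0\ge(1-s)v_0+sv_1$ for some $s$, that is, $v_0\ge v_1$. By symmetry $v_0=v_1$.
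\end{proof}

\begin{corollary}\label{cor.fibres}
In the situation of Theorem \ref{thm.main}, the fibre of $f$ over every closed point is simply connected.
\end{corollary}

\begin{proof}
The fibre is connected by Zariski's Main Theorem. By proper base change, a finite \'etale cover of it extends over the preimage of an \'etale neighbourhood of the point. This neighbourhood is strongly $F$-regular, so by Theorem \ref{thm.main} the extension is pulled back from it. Hence the cover of the fibre is trivial.
\end{proof}

\begin{corollary}\label{cor.birational}
Birational proper strongly $F$-regular varieties have isomorphic \'etale fundamental groups. Every normal proper variety birational to a projective globally $F$-regular variety is simply connected.
\end{corollary}

\begin{proof}
For the first statement, apply Theorem \ref{thm.main} to a normal variety dominating both. For the second, a connected finite \'etale cover of a projective globally $F$-regular variety $X$ is again globally $F$-regular. Both have $\chi(\cO)=1$ \cite{SS10}, so the cover has degree one. By Theorem \ref{thm.main}, every normal modification of $X$ is then simply connected. The fundamental group of any other normal proper model is a quotient of the fundamental group of such a modification.
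\end{proof}

\begin{corollary}\label{cor.fixed}
Let $\sigma$ be an automorphism of prime order $\ell\ne p$ of a strongly $F$-regular variety $X$, fixing a closed point $x$. If $Y\to X$ is an equivariant projective birational morphism with $Y$ normal, then $\sigma$ has a fixed point on $Y$ lying over $x$.
\end{corollary}

\begin{proof}
We may assume that $X$ is affine. Then $X/\sigma$ is strongly $F$-regular, since its coordinate ring is a direct summand of that of $X$. If there were no fixed point, the fibre over $x$ would give a connected \'etale cover of degree $\ell$ of a fibre of $Y/\sigma\to X/\sigma$. This contradicts Corollary \ref{cor.fibres}.
\end{proof}

\begin{remark}
Strong $F$-regularity cannot be weakened to $F$-purity or to $F$-rationality. The affine cone over an ordinary elliptic curve is $F$-pure. For $p>2$, the cone over an Enriques surface with a sufficiently ample polarization is $F$-rational. In both cases the blow-up of the vertex has a fibre which is not simply connected.

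Our proof does not cover klt singularities that are not strongly $F$-regular, because it uses the splittings \eqref{eq.split} in Lemma \ref{lem.level}.
\end{remark}

\end{document}
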